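\documentclass[english]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}

\newtheorem{mtheo}{Theorem}
\renewcommand{\themtheo}{\Alph{mtheo}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\eqdef}{\stackrel{\scriptscriptstyle\rm def}{=}}
\newcommand{\step}[1]{\smallskip\noindent\textbf{#1}}
\DeclareMathOperator{\card}{card}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\Ima}{Im}
\def\bA{\mathbf A}\def\bR{\mathbb R}\def\bZ{\mathbb Z}\def\bS{\mathbb S}
\def\bP{\mathbb P}\def\bH{\mathbb H}\def\bE{\mathbb E}
\def\cA{\mathcal A}\def\cW{\mathcal W}\def\cL{\mathcal L}\def\cM{\mathcal M}
\def\cC{\mathcal C}\def\cT{\mathcal T}\def\cH{\mathcal H}
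\def\SL{\mathrm{SL}(2,\bR)}
\def\SP{\mathrm{SP}^1_{\rm shyp}(\Sigma_N\times\bS^1)}
\def\htop{h_{\rm top}}
\def\ii{\mathrm i}
\def\sd{\mathsf d}\def\sB{\mathsf b}\def\se{\mathsf e}\def\sS{\mathsf s}

\begin{document}

\title[Nonhyperbolic measures of maximal entropy]{Nonhyperbolic measures of maximal entropy\\ need not exist:\\ Skew products and elliptic cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a large class of step skew products with circle fibers, and for an open and dense set of elliptic $\SL$ cocycles, D\'iaz, Gelfert, and Rams proved that the topological entropy of the set of points with zero Lyapunov exponent is the supremum of the entropies of the ergodic measures with zero exponent. They left open whether this supremum is attained. We show that in general it is not. For every $N\ge5$ we construct a cocycle of $N$ matrices in their class for which the supremum equals $\frac23\log(N-3)$ and no measure attains it. In the opposite direction, for every finite family of $C^1$ circle diffeomorphisms which is closed under inversion, the supremum is a maximum and equals the logarithm of the norm of an explicit operator.

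The counterexample rests on a parameter exclusion theorem for weighted sums of matrix products. This theorem also proves the conjecture of Bochi and Fayad that almost every pair of a hyperbolic and an elliptic matrix resists impurities.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A variational principle expresses a topological entropy as a supremum of metric entropies, and so raises the question whether some measure realizes it. When the entropy map is upper semi-continuous and all invariant measures compete, compactness gives a positive answer. This argument breaks down if only \emph{nonhyperbolic} measures compete, that is, ergodic measures with a vanishing Lyapunov exponent. A limit of such measures has zero exponent on average, but all of its ergodic components may be hyperbolic.

We show that this loss of compactness is a real obstruction, already for products of finitely many $2\times2$ matrices. We also exhibit a natural class of systems in which it disappears.

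\subsection{Skew products and cocycles}

Let $f_1,\ldots,f_N$ be $C^1$ diffeomorphisms of the circle, let $\sigma$ be the shift on $\Sigma_N=\{1,\ldots,N\}^\bZ$, and let
\begin{equation}\label{eq:sp}
 F\colon\Sigma_N\times\bS^1\to\Sigma_N\times\bS^1,\quad
 F(\xi,x)\eqdef(\sigma(\xi),f_{\xi_0}(x)).
\end{equation}
Write $F^n(\xi,x)=(\sigma^n(\xi),f_\xi^n(x))$ for $n\in\bZ$. The \emph{fiber Lyapunov exponent} of an invariant measure and the level set of exponent zero are
\[
 \chi(\mu)\eqdef\int\log|f_{\xi_0}'(x)|\,d\mu,\qquad
 \cL(0)\eqdef\Big\{(\xi,x)\colon\lim_{n\to\pm\infty}\frac1n\log|(f_\xi^n)'(x)|=0\Big\}.
\]
Topological entropy of noncompact sets is understood in the sense of Bowen \cite{Bow:73}.

Nonhyperbolic measures for such maps were constructed in \cite{GorIlyKleNal:05}, and with positive entropy in \cite{BocBonDia:16}. D\'iaz, Gelfert, and Rams introduced in \cite{DiaGelRam:17} a class $\SP$ of transitive nonhyperbolic skew products, see Section \ref{ssec:axioms}. The main theorem of their paper \cite{DiaGelRam:22} asserts that every $F$ in this class satisfies
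\begin{equation}\label{eq:vp}
 \htop(F,\cL(0))=\sup\{h(F,\mu)\colon\mu\in\cM_{\rm erg}(F),\ \chi(\mu)=0\}.
\end{equation}
The existence of a measure attaining the supremum is posed as an open question in \cite[Section 1.1]{DiaGelRam:22}. Later work showed that all values in between zero and the supremum are attained, even by measures with loosely Bernoulli projection \cite{DiaGelRam:23}, and extended the theory to partially hyperbolic diffeomorphisms \cite{DiaGelZha:24,DiaGelRamZha:25}. These results stop short of the supremum itself. Our first theorem shows that this is unavoidable. Let
\[
 h_N\eqdef\tfrac23\log(N-3).
\]

\begin{mtheo}\label{teo:sp}
For every $N\ge5$ there is $F\in\SP$, whose fiber maps are pairwise distinct M\"obius transformations, such that
\[
 h(F,\mu)<\htop(F,\cL(0))=h_N
 \quad\text{for every }\mu\in\cM_{\rm erg}(F)\text{ with }\chi(\mu)=0.
\]
\end{mtheo}

The examples come from cocycles. Given $\bA=(A_1,\ldots,A_N)\in\SL^N$ and a word $\xi=\xi_0\ldots\xi_{n-1}$, let $\bA_\xi\eqdef A_{\xi_{n-1}}\cdots A_{\xi_0}$. Denote by $F_\bA$ the skew product \eqref{eq:sp} given by the projective actions of the $A_i$ on $\bP^1\cong\bS^1$, and by $\sigma^+$ the one-sided shift on $\Sigma_N^+$. For a $\sigma^+$-invariant measure $\nu$ let
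\[
 \lambda_1(\bA,\nu)\eqdef\lim_{n\to\infty}\frac1n\int\log\|\bA_{\xi_0\ldots\xi_{n-1}}\|\,d\nu\ge0,
\]
and let $\cL_\bA^+(0)\subset\Sigma_N^+$ be the set of sequences along which the norms grow subexponentially. The \emph{pressure} of the norm potential is
\[
 P(t)\eqdef\sup_\nu\big(h(\sigma^+,\nu)+t\lambda_1(\bA,\nu)\big),
\]
and an invariant measure realizing it is an \emph{equilibrium state}. An \emph{irrational rotation} is a matrix conjugate to a rotation of infinite order.

\begin{mtheo}\label{teo:coc}
For every $N\ge5$ there is $\bA\in\SL^N$, whose semigroup contains a hyperbolic matrix and an irrational rotation, such that
\[
 \htop(\sigma^+,\cL_\bA^+(0))
 =\sup\{h(\sigma^+,\nu)\colon\nu\in\cM_{\rm erg}(\sigma^+),\ \lambda_1(\bA,\nu)=0\}=h_N
\]
and the supremum is not attained. Moreover, for every $t\le-1/200$ we have $P(t)=h_N$ and there is no equilibrium state.
\end{mtheo}

Such a cocycle has the two properties by which \cite[Section 2.3]{DiaGelRam:22} describes the class $\mathfrak E_{N,\rm shyp}$ of elliptic cocycles having some hyperbolicity. It is also strongly irreducible and proximal. For cocycles of the latter kind and negative $t$, Rush \cite{Rus:23} showed that an equilibrium state with the Gibbs property may fail to exist, and Mohammadpour and Quas \cite{MohQua:25} showed that uniqueness may fail. By Theorem \ref{teo:coc}, existence itself may fail.

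There is, however, a natural setting in which \eqref{eq:vp} can be sharpened. Call the family $(f_i)$ \emph{symmetric} if there is an involution $i\mapsto\bar i$ of $\{1,\ldots,N\}$ with $f_{\bar i}=f_i^{-1}$. Consider on $L^2(\bS^1,\Leb)$ the operator
\[
 T\psi\eqdef\sum_{i=1}^N|f_i'|^{1/2}\,\psi\circ f_i .
\]

\begin{mtheo}\label{teo:sym}
For every symmetric family of $C^1$ circle diffeomorphisms,
\[
 \htop(F,\cL(0))=\max\{h(F,\mu)\colon\mu\in\cM_{\rm erg}(F),\ \chi(\mu)=0\}=\log\|T\|.
\]
\end{mtheo}

No transitivity or blending hypothesis is needed here.

Our main tool has a consequence of independent interest. A pair $(H,R)$ of a hyperbolic and an elliptic matrix \emph{resists impurities} if there are $\varepsilon,\gamma>0$ such that every product of $n$ factors $H$ or $R$, at most $\varepsilon n$ of which are $R$, has norm at least $e^{\gamma n}$. Bochi and Fayad \cite{BocFay:06} conjectured that almost every pair does so; see also the discussion in \cite[Section 7]{BocMor:15}. Following Fayad and Krikorian \cite{FayKri:08}, Avila and Roblin \cite{AviRob:09} proved exponential growth when $R$ occurs $o(n/(\log n\log\log n))$ times. We obtain the full conjecture.

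\begin{mtheo}\label{teo:BF}
Let $H\in\SL$ have spectral radius $e^\lambda>1$. For Haar almost every $R\in\SL$ and every $\lambda'\in(0,\lambda)$ there is $C>0$ such that every product of $n$ factors $H$ or $R$, exactly $r$ of which are $R$, has norm at least $e^{\lambda'n-Cr}$. In particular, almost every pair of a hyperbolic and an elliptic matrix resists impurities.
\end{mtheo}

Our examples are special, and they need five generators. We do not decide whether the supremum in \eqref{eq:vp} is always attained when $N\le4$, nor whether it is attained for typical $F$.

\subsection{Loss of maximal measures: constructions and tools}

Our cocycles have $N-3$ generators with a common attracting point. A further generator sends this point into the repelling Cantor set of the remaining two. This is a heteroclinic connection, as those studied in \cite{AviBocYoc:10,BocRam:16}, except that it ends at a \emph{nonperiodic} point. A word which approaches the attracting point, crosses the connection, and then follows the itinerary of that point for the right amount of time has bounded norm. We call it a \emph{block}. The itinerary is chosen so that there are about $e^{nh_N-c\sqrt n}$ blocks made of $n$ generators. The deficit $c\sqrt n$ does not affect entropy, and hence $\htop(F,\cL(0))\ge h_N$. But it makes the blocks summable at the critical weight $e^{-nh_N}$. This is the mechanism by which transient countable Markov shifts fail to have a measure of maximal entropy \cite{Gur:70}.

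The real difficulty is the upper bound. The semigroup is not discrete, and its products cancel at every scale, with one cancellation nested inside another. All cancellations except the intended ones have to be controlled. We do so by excluding parameters in a family which preserves the connection. The induction on scales is in the tradition of \cite{FroSpe:83,You:97}. Its main feature is that it does not follow individual words. It carries a weighted sum over the \emph{shortest} words with a deep cancellation, as in a Peierls argument, and this keeps the losses at different scales from adding up.

The required transversality is read off at a single complex parameter. Complexifying monotone families goes back to Herman \cite{Her:83}, see also \cite{AviKri:15}, and we combine it with the classical weak-type estimate for functions with positive imaginary part. Theorem \ref{teo:sym} is independent of all this. It follows the operator approach of Kesten \cite{Kes:59} to symmetric random walks and the variational approach of Donsker and Varadhan \cite{DonVar:75} to principal eigenvalues.

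\subsection{Organization}

Section \ref{sec:results} states two key results, Theorems \ref{teo:excl} and \ref{teo:ex}, and deduces Theorems \ref{teo:sp} and \ref{teo:coc} from the second one. Theorem \ref{teo:excl} is proved in Section \ref{sec:excl}. Section \ref{sec:trans} gives the transversality criterion and the proof of Theorem \ref{teo:BF}. The cocycles are built in Section \ref{sec:coc}, and Theorem \ref{teo:ex} is proved in Section \ref{sec:proofex}. Section \ref{sec:sym} contains the proof of Theorem \ref{teo:sym}.

\section{Statement of results}\label{sec:results}

\subsection{Axiomatic setup}\label{ssec:axioms}

The class $\SP$ consists of the maps \eqref{eq:sp} for which there are nontrivial closed arcs $J^+,J^-$ with the following properties \cite[Section 2.1]{DiaGelRam:22}.

\step{T.} Some point has dense forward orbit and dense backward orbit under the semigroup generated by the $f_i$.

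\step{Acc$\pm$.} The forward images of the interior of $J^+$ cover $\bS^1$, and so do the backward images of the interior of $J^-$.

\step{CEC$\pm$.} There are $K_1,\ldots,K_5>0$ such that for every arc $V$ meeting $J^+$ with $|V|<K_1$, some composition $f$ of $\ell\le K_2|\log|V||+K_3$ maps $f_i$ sends $V$ over the $K_4$-neighborhood of $J^+$ and satisfies $\log|f'|\ge K_5\ell$ on $V$. The same holds for the maps $f_i^{-1}$ and $J^-$.

\begin{lemma}\label{lem:axioms}
If the semigroup generated by $\bA$ contains a hyperbolic matrix and an irrational rotation $R$, then $F_\bA\in\SP$.
\end{lemma}

\begin{proof}
Minimality of $R$ gives T, and Acc$\pm$ for any arcs. The derivatives of the powers of $R$ are uniformly bounded away from $0$ and $\infty$. A high power of the hyperbolic matrix expands as strongly as we wish on some open arc. Hence, by minimality and compactness, there are $\delta>0$ and $\ell_0$ such that on every arc of length at most $\delta$ some word of length at most $\ell_0$ has derivative at least $2$.

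Apply such words to $V$ until its image is longer than $\delta$. The number $m$ of steps is comparable to $|\log|V||$ when $|V|$ is small. If $J^+$ and $K_4$ are small enough, then a bounded power of $R$ maps any arc longer than $\delta$ over the $K_4$-neighborhood of $J^+$. The resulting word has length $O(m)$, and its derivative on $V$ is at least a constant times $2^m$. This gives CEC$+$ for $K_1$ small. The inverse matrices satisfy the same hypothesis, so CEC$-$ holds too.
\end{proof}

\subsection{Key results}\label{ssec:key}

Throughout, let
\[
 s\eqdef1/200 .
\]
Consider a countable alphabet $\cA$, the disjoint union of a set $\cA_{\rm c}$ of \emph{common} letters and a set $\cA_{\rm r}$ of \emph{rare} letters. A \emph{language} $\cW$ is a set of finite words over $\cA$ which contains the empty word and all subwords of its elements. Subwords always consist of consecutive letters. A \emph{weight} is a function $\wt\colon\cA\to(0,\infty)$. It is extended multiplicatively to words and additively to sets.

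Let $I$ be a compact interval and let $M_b\colon I\to\SL$ be given for each $b\in\cA$. For $w=b_1\ldots b_n$ let $M_w\eqdef M_{b_n}\cdots M_{b_1}$ and
\[
 \ell_\theta(w)\eqdef\log\|M_w(\theta)\|\ge0,\qquad
 c_\theta(u,v)\eqdef\ell_\theta(u)+\ell_\theta(v)-\ell_\theta(uv)\ge0 .
\]
We call $c_\theta(u,v)$ the \emph{cancellation} between $u$ and $v$. Given $\Gamma\ge1$ and $\lambda>0$, consider the following properties.

\step{(P1) (Bounds)} $\|M_b(\theta)\|\le\Gamma$ and $\|M_b(\theta)-M_b(\theta')\|\le\Gamma|\theta-\theta'|$ for all $b\in\cA$ and $\theta,\theta'\in I$.

\step{(P2) (Transversality)} $\Leb\{\theta\in I\colon c_\theta(u,v)>t\}\le\Gamma e^{-t}$ for all $t>0$ and all words $u,v$ with $uv\in\cW$.

\step{(P3) (Growth)} $\|M_w(\theta)\|\ge\Gamma^{-1}e^{\lambda|w|}$ for all $\theta\in I$ and all $w\in\cW$ having only common letters.

\begin{mtheo}[Parameter exclusion]\label{teo:excl}
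Let $I,\Gamma,\lambda$ be as above, $Q\ge1$, $0<\tau<s\lambda-\log Q$, and $\eta>0$. There is $\varepsilon>0$, depending only on these data, with the following property. If {\rm(P1)--(P3)} hold, $\wt(\cA_{\rm c})\le Q$, and $\wt(\cA_{\rm r})\le\varepsilon$, then
\[
 \sum_{w\in\cW}\wt(w)\,e^{\tau|w|}\,\|M_w(\theta)\|^{-s}<\infty
\]
for all $\theta\in I$ outside a set of measure at most $\eta$.
\end{mtheo}

For a word $\xi\in\{1,\ldots,N\}^n$ let $\varkappa(\xi)$ be the number of occurrences of the symbol $N$ in $\xi$ if there is any, and let $\varkappa(\xi)\eqdef n$ otherwise.

\begin{mtheo}[A transient cocycle]\label{teo:ex}
For every $N\ge5$ there are $\bA\in\SL^N$, with pairwise distinct projective actions, and $C\ge1$ such that:
\begin{itemize}
\item[(a)] the semigroup generated by $\bA$ contains a hyperbolic matrix and an irrational rotation;
\item[(b)] for every $n$,
\[
 \sum_{\xi\in\{1,\ldots,N\}^n}e^{\varkappa(\xi)}\|\bA_\xi\|^{-s}\le Ce^{nh_N};
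\]
\item[(c)] there are sets $\cC_m\subset\{1,\ldots,N\}^{n_m}$, $m\ge1$, with $\|\bA_\xi\|\le C$ for all $\xi\in\cC_m$, and
\[
 \lim_{m\to\infty}\frac{n_m}{m^2}=\frac32,\qquad
 \lim_{m\to\infty}\frac{\log\card\cC_m}{n_m}=h_N .
\]
\end{itemize}
\end{mtheo}

\subsection{Consequences for skew products and elliptic cocycles}

\begin{proof}[Proof of Theorems \ref{teo:sp} and \ref{teo:coc}]
Let $\bA$ be given by Theorem \ref{teo:ex} and $F=F_\bA$. By Lemma \ref{lem:axioms}, $F\in\SP$.

\begin{claim}\label{cla:strict}
Every $\sigma^+$-invariant probability $\nu$ satisfies $h(\sigma^+,\nu)-s\lambda_1(\bA,\nu)<h_N$.
\end{claim}

\begin{proof}
By (b) and Jensen's inequality,
\[
 \sum_{|\xi|=n}\nu([\xi])\big(-\log\nu([\xi])-s\log\|\bA_\xi\|+\varkappa(\xi)\big)\le nh_N+\log C .
\]
The average of $\varkappa$ is at least $n\,\nu([N])$, and it equals $n$ if $\nu([N])=0$. Divide by $n$ and let $n\to\infty$.
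\end{proof}

\begin{claim}\label{cla:level}
We have $\htop(\sigma^+,\cL_\bA^+(0))=h_N$ and $\htop(F,\cL(0))\ge h_N$.
\end{claim}

\begin{proof}
Let $Z\subset\Sigma_N^+$ be the set of concatenations $\xi^{(1)}\xi^{(2)}\ldots$ with $\xi^{(m)}\in\cC_m$. Consider a prefix of length $n$ of such a sequence which contains exactly $m$ complete words. Then $n$ is of order $m^3$, and the logarithm of the norm of the corresponding product is $O(m+n_{m+1})=o(n)$. So $Z\subset\cL^+_\bA(0)$. Choosing the $\xi^{(m)}$ independently and uniformly defines a probability on $Z$ which gives every cylinder of length $n$ measure at most $e^{-n(h_N+o(1))}$. By the mass distribution principle, $\htop(\sigma^+,Z)\ge h_N$. Conversely, by (b), at most $Ce^{n(h_N+s\epsilon)}$ words of length $n$ have norm at most $e^{\epsilon n}$. Hence $\htop(\sigma^+,\cL^+_\bA(0))\le h_N+s\epsilon$ for all $\epsilon>0$.

The projective derivative of a matrix $A$ lies between $\|A\|^{-2}$ and $\|A\|^2$. Thus, if the past of $\xi\in\Sigma_N$ repeats an elliptic word and its future is in $Z$, then $(\xi,x)\in\cL(0)$ for every $x$. So the projection of $\cL(0)$ to $\Sigma_N^+$ contains $Z$. Factor maps do not increase entropy.
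\end{proof}

Let $\mu\in\cM_{\rm erg}(F)$ with $\chi(\mu)=0$, and let $\nu$ be its projection to $\Sigma_N^+$. Compositions of circle homeomorphisms carry no fiber entropy, so $h(F,\mu)=h(\sigma^+,\nu)$ by \cite{LedWal:77}; see \cite[Section 2.3]{DiaGelRam:22}. If $\lambda_1(\bA,\nu)$ were positive, then by Oseledets' theorem every direction over $\nu$-almost every sequence would have forward fiber exponent $\pm2\lambda_1(\bA,\nu)$. Therefore $\lambda_1(\bA,\nu)=0$, and Claim \ref{cla:strict} gives $h(F,\mu)<h_N$. Together with \eqref{eq:vp} and Claim \ref{cla:level}, this proves Theorem \ref{teo:sp}.

By \eqref{eq:vp} again, the projections $\nu$ just considered have entropies arbitrarily close to $h_N$. On the other hand, for $t\le-s$ every invariant $\nu$ satisfies $h(\sigma^+,\nu)+t\lambda_1(\bA,\nu)<h_N$, by Claim \ref{cla:strict}. Together with Claim \ref{cla:level}, this proves Theorem \ref{teo:coc}.
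\end{proof}

\section{Parameter exclusion}\label{sec:excl}

In this section we prove Theorem \ref{teo:excl}. Scales $L$ are always large in terms of $I,\Gamma,\lambda,Q,\tau$, and $\eta$.

\subsection{Regular and critical words}

\begin{definition}
A word $w\in\cW$ is \emph{$L$-regular} at $\theta$ if $|w|\le L^3$ and $c_\theta(u,v)\le L$ whenever $uv$ is a subword of $w$. It is \emph{$L$-critical} if it is not $L$-regular but becomes so when its last letter is deleted. It is \emph{$L$-tame} if it is $L$-regular or $L$-critical.
\end{definition}

Subwords of regular words are regular. Removing repeatedly the shortest nonregular prefix, we write any $w\in\cW$ as
\begin{equation}\label{eq:greedy}
 w=v_1\ldots v_mv_{m+1},\quad m\ge0,
\end{equation}
with $v_1,\ldots,v_m$ being $L$-critical and $v_{m+1}$ being $L$-regular, possibly empty.

Since $\|M^{-1}\|=\|M\|$ in $\SL$, deleting a last letter changes $\ell_\theta$ by at most $\log\Gamma$. Hence, for $L\ge2\log\Gamma$, all cancellations inside an $L$-tame word $w$ are at most $2L$. By induction on $r$, for every splitting $w=u_0\ldots u_r$,
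\begin{equation}\label{eq:cut}
 \ell_\theta(w)\ge\sum_{i=0}^r\ell_\theta(u_i)-2rL .
\end{equation}
A pair of adjacent subwords is determined by three positions. So (P2) implies that for $w\in\cW$ with $|w|\le L^3$,
\begin{equation}\label{eq:bad}
 \Leb\{\theta\in I\colon w\text{ is not $L$-regular at }\theta\}\le8\Gamma L^9e^{-L}.
\end{equation}

\begin{lemma}[Stability]\label{lem:stab}
If $w$ is $L$-tame at $\theta_0$ and $|\theta-\theta_0|\le e^{-3L}$, then $\|M_w(\theta)\|\ge\frac12\|M_w(\theta_0)\|$.
\end{lemma}

\begin{proof}
Write each factor as $M_b(\theta_0)+(M_b(\theta)-M_b(\theta_0))$ and expand. A term with $r\ge1$ differences corresponds to a splitting $w=u_0b_1u_1\ldots b_ru_r$, where the $b_i$ are letters. Its norm is at most $(\Gamma e^{-3L})^r\prod_i\|M_{u_i}(\theta_0)\|$. We have $\|M_{u_i}\|\le\Gamma\|M_{u_ib_{i+1}}\|$ for $i<r$. So, by \eqref{eq:cut}, this norm is at most $(\Gamma^2e^{-L})^r\|M_w(\theta_0)\|$. Summing,
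\[
 \frac{\|M_w(\theta)-M_w(\theta_0)\|}{\|M_w(\theta_0)\|}\le(1+\Gamma^2e^{-L})^{L^3+1}-1\le\frac12. \qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{teo:excl}}\mbox{}

\step{Choice of quantifiers.}
Let $\beta\eqdef s\lambda-\log Q$ and
\[
 L_j\eqdef6^jL_0,\quad
 \tau_0\eqdef\frac{\tau+\beta}2,\quad
 \tau_{j+1}\eqdef\tau_j-\frac1{L_j},\quad
 Y\eqdef1+\frac{\Gamma}{1-e^{\tau_0-\beta}} .
\]
We take $L_0$ so large that $\tau_\infty\eqdef\lim_j\tau_j>\tau$, that $\sum_je^{-L_j/6}\le\eta$, and that the estimates below hold. Let
\[
 Z_j(w,\theta)\eqdef\wt(w)\,e^{\tau_j|w|}\,\|M_w(\theta)\|^{-s}.
\]
Denote by $Y_j(\theta)$ and $X_j(\theta)$ the sums of $Z_j(w,\theta)$ over the words which are $L_j$-regular and $L_j$-critical at $\theta$, respectively. These are Borel functions. The good parameters at scale $L_j$ are
\[
 G_j\eqdef\{\theta\in I\colon Y_j(\theta)\le4^jY,\ X_j(\theta)\le e^{-L_j/6}\}.
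\]

\begin{claim}[Initial scale]\label{cla:base}
If $\varepsilon$ is small enough, then $\Leb(I\setminus G_0)\le e^{-L_0/6}$.
\end{claim}

\begin{proof}
The words of length at most $L_0^3+1$ which contain a rare letter contribute to $Y_0$ and to $X_0$ at most
\[
 \varepsilon\sum_{n\le L_0^3+1}n(Q+\varepsilon)^{n-1}e^{\tau_0n}.
\]
Choose $\varepsilon$ so that this is at most $e^{-L_0}$. If $w$ has only common letters, then (P3) gives $Z_0(w,\theta)\le\Gamma\wt(w)e^{(\tau_0-s\lambda)|w|}$. This bound does not depend on $\theta$, and its sum over such words of length $n$ is at most $\Gamma e^{(\tau_0-\beta)n}$. Hence $Y_0\le Y$ on $I$. Treating separately the critical words longer than $L_0^3$, and using \eqref{eq:bad} for the others,
\[
 \int_IX_0\,d\theta\le|I|e^{-L_0}+|I|Ye^{(\tau_0-\beta)L_0^3}+8\Gamma YL_0^9e^{-L_0}\le e^{-L_0/3}.
\]
Now apply Markov's inequality.
\end{proof}

\begin{claim}[Inductive step]\label{cla:step}
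For every $j\ge0$, $\Leb(G_j\setminus G_{j+1})\le e^{-L_{j+1}/6}$.
\end{claim}

\begin{proof}
Write $L=L_j$ and $L'=6L$. Divide $I$ into at most $|I|e^{3L}+1$ intervals of length at most $e^{-3L}$. Let $J$ be one of them which meets $G_j$, and fix $\theta_0\in J\cap G_j$.

For $w\in\cW$ take the decomposition \eqref{eq:greedy} at scale $L$ and \emph{at the parameter $\theta_0$}, and let
\[
 \Omega(w)\eqdef e^{3smL'}\prod_{i=1}^{m+1}Z_j(v_i,\theta_0).
\]
This number does not depend on $\theta\in J$. Since $3sL'=0.09L$, we have $e^{3sL'}X_j(\theta_0)\le1/2$. Hence
\begin{equation}\label{eq:Omega}
 \sum_{w\in\cW}\Omega(w)\le Y_j(\theta_0)\sum_{m\ge0}\big(e^{3sL'}X_j(\theta_0)\big)^m\le2\cdot4^jY .
\end{equation}

Let $\theta\in J$ and suppose that $w$ is $L'$-tame at $\theta$. By \eqref{eq:cut} at scale $L'$, and by Lemma \ref{lem:stab} applied to each $v_i$,
\[
 \ell_\theta(w)\ge\sum_{i=1}^{m+1}\ell_{\theta_0}(v_i)-(m+1)\log2-2mL'.
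\]
It follows that
\begin{equation}\label{eq:dom}
 Z_{j+1}(w,\theta)\le2e^{-|w|/L}\,\Omega(w).
\end{equation}
By \eqref{eq:Omega} and \eqref{eq:dom}, $Y_{j+1}\le4^{j+1}Y$ on all of $J$.

To estimate $X_{j+1}$, we integrate \eqref{eq:dom} over the parameters at which $w$ is $L'$-critical. If $|w|>(L')^3$, then $e^{-|w|/L}\le e^{-L'}$. Otherwise \eqref{eq:bad} applies at scale $L'$. Thus
\[
 \int_JX_{j+1}\,d\theta\le4^{j+1}Y\cdot8\Gamma(L')^9e^{-L'}.
\]
There are at most $(|I|+1)e^{L'/2}$ intervals $J$, and $4^{j+1}\le L'$. So the integral of $X_{j+1}$ over the union of those which meet $G_j$ is at most
\[
 8\Gamma Y(|I|+1)(L')^{10}e^{-L'/2}\le e^{-L'/3}.
\]
Markov's inequality finishes the proof.
\end{proof}

\step{End of the proof.}
By Claims \ref{cla:base} and \ref{cla:step}, the complement of $\bigcap_jG_j$ in $I$ has measure at most $\eta$. Fix $\theta\in\bigcap_jG_j$. Cancellations in a word of length $n\ge1$ are at most $n\log\Gamma$. So all words of length $n$ in $\cW$ are $L_j$-regular, where $j$ is the least index with $L_j\ge n(1+\log\Gamma)$. For this index $4^j=O(n)$, and therefore
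\[
 \sum_{w\in\cW,\ |w|=n}\wt(w)\|M_w(\theta)\|^{-s}\le4^jYe^{-\tau_jn}=O(ne^{-\tau_\infty n}).
\]
As $\tau<\tau_\infty$, the theorem follows.\qed

\section{Transversality in monotone families}\label{sec:trans}

From now on matrices act as M\"obius transformations of the Riemann sphere. Their signs play no role. Let $\bH$ and $\bH^-$ be the open upper and lower half-planes.

\subsection{A criterion at one complex parameter}

Call the family $(M_b)_{b\in\cA}$ \emph{monotone} if each $M_b$ extends to an entire function with values in $\mathrm{SL}(2,\mathbb C)$, real on $\bR$, such that $M_b(z)(\bH)\subset\bH$ for all $z\in\bH$. Taking complements of closures, we also get $M_b(z)^{-1}(\bH^-)\subset\bH^-$. For words $u,v$ and $z\in\bH\cup\bR$ let
\[
 x_u^+(z)\eqdef M_u(z)(\ii)\in\bH,\qquad
 x_v^-(z)\eqdef M_v(z)^{-1}(-\ii)\in\bH^- .
\]

\begin{proposition}\label{pro:trans}
Consider a monotone family. Suppose that there are $z\in\bH$ and $\delta>0$ such that
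\[
 |x_v^-(z)|\le\delta^{-1}\quad\text{and}\quad|x_u^+(z)-x_v^-(z)|\ge\delta
 \quad\text{whenever }uv\in\cW .
\]
Then {\rm(P2)} holds with a constant depending only on $I$, $z$, and $\delta$.
\end{proposition}

\begin{proof}
Consider the chordal distance
\[
 [x,x']\eqdef\frac{|x-x'|}{(1+|x|^2)^{1/2}(1+|x'|^2)^{1/2}},
\]
which is invariant under $x\mapsto1/x$. The functions
\[
 \phi_1\eqdef x_u^+-x_v^-,\qquad\phi_2\eqdef1/x_v^--1/x_u^+
\]
are holomorphic on $\bH$, continuous on $\bH\cup\bR$, and have positive imaginary part. Both are at least $[x_u^+,x_v^-]$ in modulus. Hence $|\phi_1(z)|,|\phi_2(z)|\ge\delta'$, where $\delta'>0$ depends only on $\delta$.

Let $\theta\in I$ and $V=(\ii,1)\in\mathbb C^2$. For real $M$ we have $\|M\|\le|MV|\le\sqrt2\|M\|$, and the same holds for $\overline V$. Thus, at $\theta$,
\[
 [x_u^+,x_v^-]=\frac{|\det(M_uV,M_v^{-1}\overline V)|}{|M_uV|\,|M_v^{-1}\overline V|}
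 \le\frac{|\det(M_{uv}V,\overline V)|}{\|M_u\|\,\|M_v\|}\le2e^{-c_\theta(u,v)} .
\]
If $|x|\le1$ and $[x,x']\le1/10$, then $|x-x'|\le\sqrt2\,[x,x'](2+|x-x'|)$, and so $|x-x'|\le4[x,x']$. Applying this either to the points $x_u^+,x_v^-$ or to their reciprocals, we see that $c_\theta(u,v)>t\ge\log20$ implies $\min_i|\phi_i(\theta)|\le\epsilon\eqdef8e^{-t}$.

The real part of $\ii\epsilon/(\phi_i+\ii\epsilon)$ is a bounded positive harmonic function on $\bH$, continuous up to $\bR$. It is at least $1/4$ wherever $|\phi_i|\le\epsilon$, and at most $\epsilon/\delta'$ at $z$. The Poisson kernel of $z$ is bounded below on $I$ by some $p>0$. Hence
\[
 \Leb\{\theta\in I\colon|\phi_i(\theta)|\le\epsilon\}\le\frac{4\epsilon}{p\delta'} .
\]
This proves (P2) for $t\ge\log20$. For smaller $t$ it is enough that $\Gamma\ge20|I|$.
\end{proof}

\subsection{Proof of Theorem \ref{teo:BF}}

Conjugation preserves Haar measure and changes norms by a bounded factor. So we may assume $H(x)=e^{2\lambda}x$. Fix $R_0\in\SL$, let $I=[0,2\pi]$, and let
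\[
 R(\theta)\eqdef R_0\begin{pmatrix}\cos\theta&\sin\theta\\-\sin\theta&\cos\theta\end{pmatrix}.
\]
Take $H$ as the only common letter, $R$ as the only rare letter, and all words as the language. Properties (P1) and (P3) are clear.

In the coordinate $(x-\ii)/(x+\ii)$ the rotation above is multiplication by $e^{2\ii\theta}$. Hence the family is monotone. Moreover, for $z=\ii$, the map $R(z)$ sends $\bH$ into a compact set $K^+\subset\bH$, and $R(z)^{-1}$ sends $\bH^-$ into a compact set $K^-\subset\bH^-$. We may assume $\pm\ii\in K^\pm$. Then
\[
 x_u^+(z)\in\bigcup_{n\ge0}e^{2\lambda n}K^+,\qquad
 x_v^-(z)\in\bigcup_{n\ge0}e^{-2\lambda n}K^- .
\]
So $\Ima x_u^+(z)$ is bounded away from $0$ and $x_v^-(z)$ is bounded. Proposition \ref{pro:trans} gives (P2).

Apply Theorem \ref{teo:excl} with $Q=\wt(H)=1$, $\tau=s\lambda'$, and $\wt(R)=\varepsilon$. Outside a set of measure at most $\eta$, the terms $\varepsilon^re^{s\lambda'n}\|M_w(\theta)\|^{-s}$ of the series are bounded. This is the claimed estimate when $r\ge1$, and for $r=0$ it is trivial. Let $\eta\to0$ and $\lambda'\to\lambda$ along sequences. The conclusion then holds for $R(\theta)$, for every $R_0$ and almost every $\theta$. The set of pairs $(H,R)$ satisfying it is Borel and Haar measure is right invariant, so Fubini's theorem finishes the proof.\qed

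\section{Cocycles with a nonperiodic connection}\label{sec:coc}

Fix $N\ge5$ and let $\rho\eqdef(N-3)^{1/3}$, so that $e^{h_N}=\rho^2$. Choose $a\ge100$ so large that
\begin{equation}\label{eq:a}
 \lambda\eqdef\tfrac14\log a-\log2\quad\text{satisfies}\quad s\lambda-\log(\rho+5)>1 .
\end{equation}
Let $I\eqdef[1,2]$ and fix a set $\cT\subset[0,1]$ with $N-3$ elements. The construction also depends on an integer $k\ge1$, to be chosen in Section \ref{sec:proofex}. It is essential that the constants in (P1)--(P3) do not depend on $k$.

\subsection{The generators}

Let $g_\zeta(x)\eqdef x/(1-\zeta x)$. In the coordinate $X=-1/x$ this is the translation $X\mapsto X+\zeta$. Consider the maps
\[
 D_\zeta\eqdef g_\zeta/a,\quad
 S_{y,\zeta}\eqdef y+g_\zeta,\quad
 B(x)\eqdef ax-(a-1),\quad
 E(x)\eqdef ax+(a-1).
\]
Their matrices are, in this order,
\[
 \begin{pmatrix}a^{-1/2}&0\\-\zeta a^{1/2}&a^{1/2}\end{pmatrix},\quad
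 \begin{pmatrix}1-y\zeta&y\\-\zeta&1\end{pmatrix},\quad
 \begin{pmatrix}a^{1/2}&\mp(a-1)a^{-1/2}\\0&a^{-1/2}\end{pmatrix}.
\]
The point $0$ is attracting for every $D_\zeta$. The repelling points of $B$ and $E$ are $1$ and $-1$. Let $\sB$ and $\se$ be letters standing for $B$ and $E$, and consider the itinerary
\[
 \omega=\omega_1\omega_2\ldots\eqdef\se^k\,\sB^2\se\,\sB^4\se\,\sB^6\se\ldots
\]
Let $q_j\eqdef1$ if $\omega_j=\sB$ and $q_j\eqdef-1$ if $\omega_j=\se$, and put
\[
 y_j\eqdef\Big(1-\frac1a\Big)\sum_{r\ge0}q_{j+1+r}\,a^{-r},\quad j\ge0 .
\]
The map represented by $\omega_{j+1}$ sends $y_j$ to $y_{j+1}$, and
\begin{equation}\label{eq:y}
 |y_j|\le1,\qquad|y_j-q_{j+1}|\le2/a .
\end{equation}

We use the following \emph{elementary letters}, where $t\in\cT$:
\[
\begin{array}{c|ccccc}
 \text{letter}&\sd_t&\sd_*&\sB&\se&\sS\\\hline
 \text{matrix}&D_{\theta+t}&D_\theta&B&E&S_{y_0,\theta}\\
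 \text{weight}&\rho^{-2}&1&\rho^{-1}&\rho^{-2}&\rho^{-2}
\end{array}
\]
The letters $\sd_t$ and $\sd_*$ are called \emph{$\sd$-letters}. The cocycle $\bA=\bA(k,\theta)$ consists of the matrices of the $N$ words
\begin{equation}\label{eq:gen}
 \sd_t\ \ (t\in\cT),\qquad\sB\sB,\qquad\se,\qquad\sd_*^k\,\sS,
\end{equation}
the last of which corresponds to the symbol $N$. We call these words \emph{generators}. Each has weight $\rho^{-2}=e^{-h_N}$.

\subsection{Blocks and recoding}

\begin{definition}
A \emph{block of order $j\ge0$} is a word
\[
 d_1\ldots d_j\,\sS\,\omega_1\ldots\omega_j,
\]
where the last $\min\{j,k\}$ of the letters $d_r$ are $\sd_*$ and the others are of the form $\sd_t$, $t\in\cT$. It is \emph{short} if $j<k$ and \emph{long} otherwise.
\end{definition}

\begin{lemma}\label{lem:block}
The matrix of a block of order $j$ is $S_{y_j,\kappa_j\theta+t}$, where $\kappa_j\eqdef\sum_{r=0}^ja^{-r}\in[1,\frac32]$ and $t\in[0,2]$ does not depend on $\theta$. If $j\le k$, then $t=0$.
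\end{lemma}

\begin{proof}
Let $d_r$ have matrix $D_{\theta+t_r}$. In the coordinate $X$ it acts by $X\mapsto a(X+\theta+t_r)$. So $d_1\ldots d_j$ followed by $g_\theta$ acts by $X\mapsto a^j(X+\kappa_j\theta+t)$, with $t=\sum_ra^{1-r}t_r$. Hence $d_1\ldots d_j\sS$ is the map $y_0+a^{-j}g_{\kappa_j\theta+t}$. The word $\omega_1\ldots\omega_j$ is an affine map of slope $a^j$ which sends $y_0$ to $y_j$.
\end{proof}

Let $\cA$ be the alphabet whose \emph{common} letters are the $\sd$-letters, $\sB$, $\se$, and the short blocks, and whose \emph{rare} letters are the long blocks. A block inherits its matrix and weight from its spelling.

Given $\xi\in\{1,\ldots,N\}^n$, spell it in elementary letters using \eqref{eq:gen}. Around each letter $\sS$ take the longest block which occurs there. These blocks do not overlap, because each one extends to the left only through $\sd$-letters and to the right only through $\sB$ and $\se$. Regarding each of them as one letter, we get a word $w(\xi)$ over $\cA$. The map $\xi\mapsto w(\xi)$ is injective, and
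\begin{equation}\label{eq:recode}
 M_{w(\xi)}=\pm\bA_\xi,\qquad\wt(w(\xi))=e^{-nh_N},\qquad|w(\xi)|\ge\varkappa(\xi).
\end{equation}
Let $\cW$ be the language of all subwords of the words $w(\xi)$. Its elements have two properties.

\step{(W1)} A block of order $j$ which is preceded by a $\sd$-letter is not followed by the letter $\omega_{j+1}$.

\step{(W2)} A short block is preceded by $\sd_*$ unless it is the first letter, and it is never followed by $\se$.

\smallskip
Indeed, (W1) expresses that the blocks were taken as long as possible. In $w(\xi)$, a short block of order $j$ is preceded by the remaining $k-j$ letters $\sd_*$ of its generator, and $\omega_{j+1}=\se$. This gives (W2).

\begin{lemma}[Weights]\label{lem:weights}
We have $\wt(\cA_{\rm c})\le\rho+5$, and $\wt(\cA_{\rm r})\to0$ as $k\to\infty$.
\end{lemma}

\begin{proof}
The letters $\sd_t$ have total weight $(N-3)\rho^{-2}=\rho$. The short block of order $j$ has weight $\rho^{-2-2j}$. As $\rho^3\ge2$,
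\[
 \wt(\cA_{\rm c})\le\rho+3+\frac1{\rho^2-1}\le\rho+5 .
\]
Let $j\ge k$, and suppose that $\se$ occurs $k+m$ times in $\omega_1\ldots\omega_j$. The blocks of order $j$ then have total weight
\[
 \rho^{j-k}\cdot\rho^{-2}\cdot\rho^{-j-(k+m)}=\rho^{-2k-2-m}.
\]
Each $m\ge0$ arises for $2m+3$ values of $j$. So $\wt(\cA_{\rm r})=\rho^{-2k-2}\sum_{m\ge0}(2m+3)\rho^{-m}$.
\end{proof}

\subsection{Growth of common words}

\begin{lemma}\label{lem:growth}
If $w\in\cW$ has only common letters and $\theta\in I$, then $\|M_w(\theta)\|\ge a^{-1/4}e^{\lambda|w|}$.
\end{lemma}

\begin{proof}
For $V=(V_1,V_2)\in\bR^2$ let $|V|$ be the maximum norm, and call $x=V_1/V_2$ its direction. Consider the sets of directions
\[
 U_0\eqdef\{|x|\le\tfrac1{10}\},\quad
 U_\infty\eqdef\{|x|\ge10\}\cup\{\infty\},\quad
 U_*\eqdef\{|x+1|\le\tfrac12\}.
\]
The parameters $\zeta$ of all common letters lie in $[1,3]$. For directions in $U_0\cup U_\infty\cup U_*$,
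\[
 |V_2-\zeta V_1|\ge\tfrac12|V|,\qquad|V_1-(1-\tfrac1a)V_2|\ge\tfrac12|V| .
\]
For directions in $U_0\cup U_\infty$ we also have $|V_1+(1-\frac1a)V_2|\ge\frac12|V|$. Inspecting the matrices, we obtain:
\begin{itemize}
\item a $\sd$-letter sends $U_0\cup U_\infty\cup U_*$ into $U_0$;
\item $\sB$ sends $U_0\cup U_\infty\cup U_*$ into $U_\infty$, and $\se$ sends $U_0\cup U_\infty$ into $U_\infty$;
\item a short block sends $U_0$ into $U_*$, by \eqref{eq:y} and since $|g_\zeta|\le1/7$ on $U_0$.
\end{itemize}
The norm of the vector is multiplied by at least $\sqrt a/2$ in the first two cases, and by at least $1/2$ in the third.

Start with $V=(0,1)$. By (W2), each letter of $w$ is applied to a direction for which it is listed above, and at least $(|w|-1)/2$ letters are not blocks. Hence $|M_wV|\ge2^{-|w|}a^{(|w|-1)/4}$.
\end{proof}

\subsection{Transversality}

The family $(M_b)_{b\in\cA}$ is monotone, because $g_\zeta(\bH)\subset\bH$ when $\Ima\zeta\ge0$. The next lemma says that, once the blocks have been absorbed into letters, no cancellation persists for all parameters.

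\begin{lemma}\label{lem:sep}
For $z=10\ii$ and $uv\in\cW$, we have $|x_v^-(z)|\le1$ and $|x_u^+(z)-x_v^-(z)|\ge1/200$.
\end{lemma}

\begin{proof}
Fix $w=b_1\ldots b_n\in\cW$. For $0\le r\le n$ let
\[
 x_r\eqdef x^+_{b_1\ldots b_r}(z)\in\bH,\qquad
 x_r'\eqdef x^-_{b_{r+1}\ldots b_n}(z)\in\bH^-,\qquad
 \delta_r\eqdef|x_r-x_r'|>0 .
\]
Thus $x_0=\ii$, $x_n'=-\ii$, and $M_{b_r}(z)$ sends $x_{r-1}$ to $x_r$ and $x_{r-1}'$ to $x_r'$.

\step{Location of the orbits.}
Each $\sd$-letter is of the form $D_\zeta$ and each block of the form $S_{y_j,\zeta}$, where by Lemma \ref{lem:block}
\[
 \Ima\zeta\ge10,\qquad|\zeta|\le20 .
\]
So $|g_\zeta|\le1/10$ on $\bH$, and $|g_\zeta^{-1}|=|g_{-\zeta}|\le1/10$ on $\bH^-$. The maps $B^{-1}$ and $E^{-1}$ preserve the closed unit disk. Hence $|x_r'|\le1$ for all $r$, and:
\begin{itemize}
\item[(i)] if $b_{r+1}$ is a $\sd$-letter or a block, then $|x_r'|\le1/10$;
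\item[(ii)] if $b_{r+1}=\sB$, then $|x_r'-1|\le2/a$, and if $b_{r+1}=\se$, then $|x_r'+1|\le2/a$;
\item[(iii)] if $b_r$ is a $\sd$-letter, then $|x_r|\le1/10$;
\item[(iv)] if $b_r$ is a block of order $j$, then $|x_r-y_j|\le1/10$.
\end{itemize}
Call an occurrence of a block of order $j$ in $w$ \emph{matched} if it is followed by the letter $\omega_{j+1}$. By (W1), a $\sd$-letter never precedes a matched block.

\begin{claim}\label{cla:nonreal}
If $b_{r+1}$ is a $\sd$-letter or an unmatched block, then $|1/x_r'|\le25$ and $\delta_r>1/100$.
\end{claim}

\begin{proof}
We prove the first bound by downward induction on $r$. Suppose that $b_{r+1}$ is an unmatched block of order $j$. Then $x_{r+1}'$ equals $-\ii$, or has modulus at most $1/10$, or is within $2/a$ of $-q_{j+1}$. By \eqref{eq:y}, $|x_{r+1}'-y_j|\ge1/2$. So
\[
 -1/x_r'=-1/(x_{r+1}'-y_j)-\zeta
\]
has modulus at most $22$. Suppose now that $b_{r+1}$ is a $\sd$-letter. It does not precede a matched block, so $|1/x_{r+1}'|\le25$ by induction, by (ii), or because $x_{r+1}'=-\ii$. Then
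\[
 -1/x_r'=-1/(ax_{r+1}')-\zeta
\]
has modulus at most $25$.

In both cases $\Ima(-1/x_r')\le-10$. Hence $\Ima x_r'\le-10/25^2<-1/100$, while $\Ima x_r>0$.
\end{proof}

\step{A minimal position.}
Choose $r$ minimizing $\delta_r$, and assume by contradiction that $\delta_r<1/200$. Then $0<r<n$, as $\delta_0,\delta_n\ge1$. The letter $b_r$ is neither $\sB$ nor $\se$, since otherwise $\delta_{r-1}=\delta_r/a$.

Suppose that $b_r$ is a $\sd$-letter. By (ii) and (iii), $b_{r+1}$ is neither $\sB$ nor $\se$. By Claim \ref{cla:nonreal} it must be a matched block, which contradicts (W1).

So $b_r$ is a block, with matrix $S_{y_j,\zeta}$ say. By (iv) and \eqref{eq:y}, $|x_r'-q_{j+1}|<1/5$. By (i) and (ii), this forces $b_{r+1}=\omega_{j+1}$, so that $b_r$ is matched. Let $\alpha\eqdef x_r-y_j$ and $\alpha'\eqdef x_r'-y_j$. Both $\alpha'$ and $1/\zeta$ lie in $\bH^-$, and hence
\[
 |1+\zeta\alpha'|=|\zeta|\,|\alpha'+1/\zeta|\ge\frac{\Ima\zeta}{|\zeta|}\ge\frac12,\qquad
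 |1+\zeta\alpha|\ge\frac12-20\delta_r\ge\frac25 .
\]
Therefore
\[
 \delta_{r-1}=|g_{-\zeta}(\alpha)-g_{-\zeta}(\alpha')|=\frac{\delta_r}{|1+\zeta\alpha|\,|1+\zeta\alpha'|}\le5\delta_r .
\]
Together with (i), this gives $|x_{r-1}|<1/2$. In particular $r\ge2$, and $b_{r-1}$ is not a block by (iv). It is not a $\sd$-letter either, because $b_r$ is matched. So $b_{r-1}$ is $\sB$ or $\se$, and $\delta_{r-2}=\delta_{r-1}/a<\delta_r$. This contradicts the choice of $r$.
\end{proof}

\section{Proof of Theorem \ref{teo:ex}}\label{sec:proofex}

\step{Choice of $k$ and $\theta$.}
Consider the family and the language of Section \ref{sec:coc}. Property (P1) follows from Lemma \ref{lem:block} and \eqref{eq:y}. Property (P2) follows from Lemma \ref{lem:sep} and Proposition \ref{pro:trans}, and (P3) is Lemma \ref{lem:growth}. All three hold with a constant $\Gamma$ which depends only on $a$.

By \eqref{eq:a}, Theorem \ref{teo:excl} applies with $Q=\rho+5$, $\tau=1$, and $\eta=1/2$. It provides $\varepsilon>0$ independent of $k$. By Lemma \ref{lem:weights}, we can fix $k$ so that $\wt(\cA_{\rm r})\le\varepsilon$. Then, for $\theta$ in a subset of $I$ of measure at least $1/2$,
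\begin{equation}\label{eq:finite}
 \sum_{w\in\cW}\wt(w)\,e^{|w|}\,\|M_w(\theta)\|^{-s}<\infty .
\end{equation}

The block of order $k$ is $\sd_*^k\sS\,\se^k$, a concatenation of generators. Its matrix has trace $2-y_k\kappa_k\theta$. As $q_{k+1}=1$, this trace lies in $(-2,2)$ and is strictly monotone in $\theta\in I$. So the matrix is an irrational rotation for all but countably many $\theta$. Fix such a $\theta$ for which \eqref{eq:finite} holds, and let $\bA=\bA(k,\theta)$.

The maps $D_{\theta+t}$ are pairwise distinct and fix $0$. The other three generators send $0$ to the distinct nonzero points $1-a^2$, $a-1$, and $y_0$. So the projective actions are pairwise distinct.

\step{Properties (a) and (b).}
The matrix $E$ is hyperbolic, so (a) holds. Restrict the sum \eqref{eq:finite} to the words $w(\xi)$ with $|\xi|=n$. By \eqref{eq:recode} and injectivity of the recoding, we get (b).

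\step{Property (c).}
For $m\ge1$ let $j\eqdef k+m^2+2m$, so that
\[
 \omega_1\ldots\omega_j=\se^k\,\sB^2\se\,\sB^4\se\ldots\sB^{2m}\se .
\]
Every block of order $j$ is then a concatenation of
\[
 n_m\eqdef(m^2+2m)+1+\Big(k+\frac{m(m+1)}2+m\Big)
\]
generators. Let $\cC_m$ be the set of the corresponding words over $\{1,\ldots,N\}$. Their matrices have norm at most $\Gamma$, and $\card\cC_m=(N-3)^{m^2+2m}$. Hence $n_m/m^2\to3/2$ and $n_m^{-1}\log\card\cC_m\to\frac23\log(N-3)$.\qed

\section{Symmetric families: Proof of Theorem \ref{teo:sym}}\label{sec:sym}

Let $U_i\psi\eqdef|f_i'|^{1/2}\psi\circ f_i$. These operators are unitary and $U_i^*=U_{\bar i}$, so $T=\sum_iU_i$ is self-adjoint. By \cite[Theorem 1]{Bow:73}, an invariant measure giving full mass to $\cL(0)$ has entropy at most $\htop(F,\cL(0))$. Therefore the theorem follows from the next two lemmas.

\begin{lemma}
We have $\htop(F,\cL(0))\le\log\|T\|$.
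\end{lemma}

\begin{proof}
Fix $\epsilon>0$. Call $(\xi,x)$ \emph{$n$-good} if $\big|\log|(f_\xi^j)'(x)|\big|\le\epsilon n$ for $0\le j\le n$. Every point of $\cL(0)$ is $n$-good for all large $n$. Take $n$ so large that each $\log|f_i'|$ varies by at most $\epsilon$ over distances at most $e^{-\epsilon n}$. If $(\xi,x)$ is $n$-good and $|y-x|\le e^{-3\epsilon n}$, then induction on $j\le n$ gives
\[
 \big|\log|(f_\xi^j)'(y)|\big|\le\epsilon(n+j),\qquad|f_\xi^j(y)-f_\xi^j(x)|\le e^{-\epsilon n}.
\]
In particular $\int|(f_\xi^n)'|^{1/2}\,dy\ge e^{-4\epsilon n}$. The sum of these integrals over all words $\xi_0\ldots\xi_{n-1}$ is $\langle T^n1,1\rangle\le\|T\|^n$. So at most $e^{4\epsilon n}\|T\|^n$ words occur for $n$-good points.

Divide the circle into $O(e^{3\epsilon n})$ arcs of length at most $e^{-3\epsilon n}$. We see that, for any $\gamma>0$ and $n$ large, the $n$-good points are covered by $O(e^{7\epsilon n}\|T\|^n)$ sets whose first $n$ iterates have diameter less than $\gamma$. Hence, for every $n_0$, the set of points which are $n$-good for all $n\ge n_0$ has entropy at most $\log\|T\|+7\epsilon$. Bowen's entropy is countably stable, and $\epsilon$ is arbitrary.
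\end{proof}

\begin{lemma}
There is $\mu\in\cM_{\rm erg}(F)$ with $\chi(\mu)=0$ and $h(F,\mu)\ge\log\|T\|$.
\end{lemma}

\begin{proof}
Call a probability $m$ on $\{1,\ldots,N\}\times\bS^1$ \emph{reversible} if it is invariant under the involution $\iota(i,x)\eqdef(\bar i,f_i(x))$. Let $\cH(m)$ be the conditional entropy of $i$ given $x$. Reversible measures form a compact set. The function $\cH$ is upper semi-continuous at every $m$, because $\cH(m)$ is the infimum of the conditional entropies of $i$ given finite partitions of $\bS^1$ into arcs whose endpoints are null for $m$. So $\cH$ attains its maximum over the reversible measures.

\step{The maximum is at least $\log\|T\|$.}
As $T$ is self-adjoint and preserves positivity, $\|T\|$ is the supremum of $r\eqdef\langle T\psi,\psi\rangle$ over continuous $\psi>0$ of norm one. For such $\psi$ let
\[
 dm(i,x)\eqdef r^{-1}\psi(x)\,U_i\psi(x)\,dx .
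\]
The change of variables $y=f_i(x)$ shows that $m$ is reversible. The conditional probability of $i$ given $x$ is $U_i\psi(x)/T\psi(x)$. The function $\log(U_i\psi/\psi)$ changes sign under $\iota$, so its integral vanishes. By Jensen's inequality,
\[
 \cH(m)=\int\log\frac{T\psi}{\psi}\,dm\ge-\log\int\frac{\psi}{T\psi}\,dm=\log r .
\]

\step{A reversible Markov chain.}
Let now $m$ be a maximizer, and let $p_i(x)$ be the conditional probability of $i$ given $x$. Consider the chain which, at the point $x_n$, chooses $\xi_n=i$ with probability $p_i(x_n)$ and moves to $x_{n+1}=f_{\xi_n}(x_n)$. By reversibility, $m$ is a stationary law for $(\xi_n,x_n)$. Take the stationary chain indexed by $\bZ$, and let $\hat\mu$ be the law of $(\xi,x_0)$. It is $F$-invariant, and by the Markov property
\[
 h(F,\hat\mu)\ge H(\xi_0\mid x_0,\xi_{-1},\xi_{-2},\ldots)=\cH(m)\ge\log\|T\| .
\]

Given $x_0$, the sequences $(\xi_0,\xi_1,\ldots)$ and $(\bar\xi_{-1},\bar\xi_{-2},\ldots)$ are independent. By reversibility they have the same law. Since $f_\xi^{-n}=f_{\bar\xi_{-n}}\circ\cdots\circ f_{\bar\xi_{-1}}$, the limits
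\[
 \chi^\pm\eqdef\lim_{n\to\infty}\frac1n\log|(f_\xi^{\pm n})'(x_0)|
\]
are also independent and equally distributed given $x_0$. By Birkhoff's theorem, $\chi^-=-\chi^+$ almost surely. Therefore
\[
 -\bE\big[(\chi^+)^2\big]=\bE[\chi^+\chi^-]=\bE\big[\bE(\chi^+\mid x_0)^2\big]\ge0,
\]
and $\chi^+=0$ almost surely. So almost every ergodic component of $\hat\mu$ has zero exponent. Their entropies average to $h(F,\hat\mu)$, and hence some component $\mu$ with zero exponent has entropy at least $\log\|T\|$.
\end{proof}

\end{document}
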